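# Multilevel Value Iteration: Solving Markov Decision Processes in Time Õ(nnz(P) + M/(1−γ))

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that value iteration can be run with polylogarithmically many samples per state–action pair per step, on average. For a discounted Markov decision process with $M$ state–action pairs and horizon $H=1/(1-\gamma)$, this gives a high-accuracy algorithm with running time $\tilde O(\mathrm{nnz}(P)+MH)$. With a generative model, the algorithm takes $\tilde O(MH^3/\varepsilon^2)$ time and samples and $\tilde O(M)$ memory for every $\varepsilon\le H$. For weakly communicating average-reward problems it takes $\tilde O(M(1+\mathrm{sp}(h^*))/\varepsilon^2)$ time and samples and $\tilde O(M)$ memory, with no prior knowledge. The last two bounds are optimal up to logarithms, so they close the gap between model-free and model-based methods in both settings. We also improve the batch–sample trade-off of Jin, Karmarkar, Sidford and Wang quadratically, and show that $\tilde O(\sqrt H)$ products with the transition matrix suffice.

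## 1. Introduction

A Markov decision process (MDP) has $n$ states, $M\ge n$ state–action pairs, known rewards $r\in[0,1]^M$, and a row-stochastic transition matrix $P\in\mathbb R^{M\times n}$. For a discount $\gamma\in[0,1)$, put $H=1/(1-\gamma)$. Let $v^\pi$ be the value of a deterministic stationary policy $\pi$, and let $v^*$ be the optimal value. We call $(v,\pi)$ an **$\varepsilon$-solution** if
$$v^*-\varepsilon\mathbf 1\le v\le v^\pi .$$
In that case both $v$ and $\pi$ are $\varepsilon$-optimal at every state.

As in [JKSW25], there are two ways to access $P$.

- A **batch query** returns $Px$ for a chosen $x\in\mathbb R^n$.
- A **sample round** returns, for each pair $(s,a)$, one next state with law $P(\cdot\mid s,a)$. Different rounds are independent. We allow dependence between different pairs within a round. With a generative model, a round costs $M$ samples and $O(M)$ time.

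We use unit-cost real arithmetic and measure memory in words. The notation $\tilde O$ hides polylogarithmic factors in all parameters, including $1/\varepsilon$ and the inverse failure probability $1/\delta$. We write $\mathrm{sp}(x)=\max x-\min x$.

### 1.1 The best previous results

**Explicit MDPs.** Value iteration takes $\tilde O(\mathrm{nnz}(P)H)$ time. Variance reduction gave $\tilde O(\mathrm{nnz}(P)+MH^3)$ [SWWY18] and then $\tilde O(\mathrm{nnz}(P)+MH^2)$ [JKSW24]. Jin, Karmarkar, Sidford and Wang [JKSW25] obtained
$$\tilde O\big(\mathrm{nnz}(P)+\sqrt{\mathrm{nnz}(P)\,M}\;H\big).$$
Interior point methods depend only logarithmically on $H$ but take superquadratic time in $n$, for example $\tilde O(Mn+n^{2.5})$ [B+21]. See [GST26] for a recent account.

**Generative model, discounted.** The minimax sample complexity is $\tilde\Theta(MH^3/\varepsilon^2)$ for all $\varepsilon$ up to a constant times $H$ [AMK13, LWCC20, ZC26a]. The algorithms that cover this whole range are model-based: they store an empirical MDP and then solve it. Matching running time, and matching sample complexity in $\tilde O(M)$ memory ("model-free"), were obtained for $\varepsilon\le1$ in [SWWYY18] and for $\varepsilon\le\sqrt H$ in [JKSW24]. The latter paper asks whether the gap between model-free and model-based methods can be closed.

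**Generative model, average reward.** For weakly communicating MDPs with optimal bias $h^*$ and $\mathrm{sp}(h^*)\geq1$, the minimax sample complexity is $\tilde\Theta(M\,\mathrm{sp}(h^*)/\varepsilon^2)$. It is attained by a model-based method [JS21, WWY22, ZC24]. The best model-free bounds are $\tilde O(M\,\mathrm{sp}(h^*)^2/\varepsilon^2)$ [LBC25] and $\tilde O\big(M[\mathrm{sp}(h^*)/\varepsilon^2+\kappa^2/\varepsilon]\big)$ [ZC26b]. Here $\kappa$ is a condition number that is not bounded in terms of $\mathrm{sp}(h^*)$.

**Batch queries versus samples.** For $1\le B\le H$, [JKSW25] solves a discounted MDP with $\tilde O(B)$ batch queries and $\tilde O((H/B)^2)$ sample rounds.

### 1.2 New results

Each theorem holds with probability at least $1-\delta$, for any given $\delta\in(0,1)$.

**Theorem 1 (explicit MDPs).** For $0<\varepsilon\le H$, an $\varepsilon$-solution can be computed with $O(\log(2H/\varepsilon))$ batch queries, $\tilde O(H)$ sample rounds, $\tilde O(MH)$ further time, and $O(M\log(2H))$ memory. If $P$ is given explicitly, the total time is
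$$\tilde O\big(\mathrm{nnz}(P)+MH\big).$$

So once the input has been read, an arbitrary MDP costs no more, up to logarithms, than value iteration on a deterministic one. The gain over [JKSW24, JKSW25] is as large as $\sqrt H$. Dense MDPs are now solved in nearly linear time for $H\le n$, where those methods needed $H\le\sqrt n$.

**Theorem 2 (generative model).** For every $N\ge H$, there is an algorithm that uses no batch queries, $\tilde O(N)$ sample rounds, $\tilde O(MN)$ time and $O(M\log(2H))$ memory, and returns an $\varepsilon_N$-solution with
$$\varepsilon_N=H\sqrt{\frac{1+\mathrm{sp}(v^*)}{N}} .$$
In particular, for every $0<\varepsilon\le H$, an $\varepsilon$-solution takes $\tilde O(MH^3/\varepsilon^2)$ time and samples.

The proof gives a sharper instance-dependent bound, (11) below.

**Theorem 3 (average reward).** Let the MDP be weakly communicating, let $\Lambda^*=\max\{1,\mathrm{sp}(h^*)\}$, and let $0<\varepsilon\le1$. There is an algorithm that does not know $\Lambda^*$ and returns a policy whose gain is $\varepsilon$-optimal from every state. It uses $\tilde O(M\Lambda^*/\varepsilon^2)$ time and generative-model samples, and $O(M\log(2\Lambda^*/\varepsilon))$ memory.

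By the lower bounds cited above, Theorems 2 and 3 are minimax optimal in both samples and time, up to logarithms. Their memory exceeds the $O(M)$ words of [JKSW24, LBC25, ZC26b] by one logarithmic factor.

**Theorem 4 (query complexity).** For $0<\varepsilon\le H$ and $1\le B\le H$, an $\varepsilon$-solution can be computed with $\tilde O(B)$ batch queries and $\tilde O(H/B)$ sample rounds. It can also be computed with $\tilde O(\sqrt H)$ batch queries and no samples.

By contrast, methods confined to the span of past iterates and their Bellman updates need $\Omega(H)$ steps [GG23].

### 1.3 The idea, and what is borrowed

Value iteration runs for about $H$ steps. We split the change in the iterate over dyadic time scales. The increment at scale $2^k$ is estimated once every $2^k$ steps from $\tilde O(2^k)$ samples, so each scale costs $\tilde O(1)$ samples per step.

In the sup norm this is far too few samples. An increment of size $2^k$ is estimated with error about $2^{k/2}$, while value iteration tolerates only constant error per step. Three facts overcome this.

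1. If all estimates are lower bounds, only the errors along an optimal policy matter.
2. Along that policy, the time-averaged Bellman residual is at most twice the time-averaged estimation error, plus a small term.
3. Conversely, for any monotone sequence of iterates, the time-averaged estimation error is at most a small multiple of the time-averaged residual, plus a small term. This is Lemma 3, the main new ingredient.

Together these facts give a contraction in a norm that measures residuals along the optimal policy.

Reference vectors, monotone underestimates, and the way we extract a policy come from [SWWY18, SWWYY18]. Lemma 2 extends the total-variance argument of [AMK13] from the square to other convex functions. Applying such arguments to error vectors goes back at least to [LWCC20]. Sampling at several scales is the idea of multilevel Monte Carlo [G08] and nested variance reduction [ZXG18]. Other credits appear where they are used.

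## 2. Notation and a one-sided estimator

Inequalities, absolute values and scalar functions of vectors are entrywise.

Fix an optimal policy $\pi^*$. It is used only in the analysis. For a vector or matrix indexed by pairs, the subscript $\pi$ selects the rows $(s,\pi(s))$. Put
$$Q=P_{\pi^*},\qquad A=I-\gamma Q,\qquad G=A^{-1}=\sum_{i\ge0}\gamma^iQ^i .$$
Then $G\ge0$ entrywise, $G\mathbf 1=H\mathbf 1$, and $Av^*=r_{\pi^*}$. Define the **residual norm**
$$\|x\|_\star=\big\|\,G\,|Ax|\,\big\|_\infty .$$
Since $x=GAx$, we have $\|x\|_\infty\le\|x\|_\star$. Also $\|v^*\|_\star=\|v^*\|_\infty\le H$.

For $\beta>0$, let $\psi_\beta(z)=\min\{z^2/\beta,|z|\}$. For a finitely supported random variable $X\ge0$ with mean $\mu$, and for $\alpha\in(0,1]$, define
$$F_\alpha(X)=\inf_{\beta\ge\mu,\ \beta>0}\big\{\mathbb E\,\psi_\beta(X-\mu)+\alpha\beta\big\}.$$
Taking $\beta=\mu+\sqrt{\mathrm{Var}(X)/\alpha}$ gives
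$$F_\alpha(X)\le2\sqrt{\alpha\,\mathrm{Var}(X)}+\alpha\mu. \tag{1}$$
(If $\mu=0$, both sides vanish.)

We use Feige's inequality [F06, Theorem 1]: *if $Y_1,\dots,Y_q$ are independent, nonnegative and have mean $1$, then $\Pr[\sum_iY_i<q+1]\ge1/13$.*

**Lemma 1.** Let $L\ge1$ be an integer and $q=\lceil2L/\alpha\rceil$. Draw $13L$ independent groups of $q$ independent copies of $X$. Let $\hat\mu$ be the smallest group sum divided by $q+1$. With probability at least $1-14Le^{-L}$,
$$0\le\mu-\hat\mu\le F_\alpha(X).$$

*Proof.* We may assume $\mu>0$. By Feige's inequality, $\Pr[\hat\mu>\mu]\le(12/13)^{13L}\le e^{-L}$.

The expression defining $F_\alpha(X)$ is continuous on $[\mu,\infty)$ and tends to infinity. Fix a minimizer $\beta$. Then $Y=(X-\mu)/\beta\ge-1$ and $\mathbb EY=0$. For $y\ge-1$ we have $e^{-y}\le1-y+\min\{y^2,|y|\}$. Writing $\Psi=\mathbb E\,\psi_\beta(X-\mu)$, we get $\mathbb Ee^{-Y}\le e^{\Psi/\beta}$.

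By Markov's inequality, each group sum is at least $q\mu-q\Psi-L\beta$, except with probability $e^{-L}$. If this holds for all groups, then
$$\mu-\hat\mu\le\frac{\mu+q\Psi+L\beta}{q+1}\le\Psi+\frac{(L+1)\beta}{q}\le\Psi+\alpha\beta .$$
The total failure probability is at most $(13L+1)e^{-L}$. ∎

The estimator does not use $\beta$. Once it has succeeded, we may therefore bound its error using any admissible $\beta$, including one that depends on later samples.

For $x\in\mathbb R^n_{\ge0}$, let $\mathrm{Low}_\alpha(x)\in\mathbb R^M$ be the result of applying this estimator to every row, with $X=x(s')$ and $s'\sim P(\cdot\mid s,a)$. A call uses $O(L^2/\alpha)$ fresh sample rounds, $O(ML^2/\alpha)$ time and $O(M)$ memory. The call **succeeds** if the conclusion of Lemma 1 holds in every row.

Let $F_\alpha(x)\in\mathbb R^n$ have $s$-th entry $F_\alpha(x(s'))$, where $s'\sim Q(s,\cdot)$. A successful call satisfies
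$$\mathrm{Low}_\alpha(x)\le Px,\qquad \big(Px-\mathrm{Low}_\alpha(x)\big)_{\pi^*}\le F_\alpha(x). \tag{2}$$

## 3. Fluctuations of a monotone sequence

This section is deterministic.

**Lemma 2.** Let $\phi:[0,\Delta]\to[0,\infty)$ be convex and $\ell$-Lipschitz, with $\phi(0)=0$. For $x\in[0,\Delta]^n$, put $\Gamma(x)=Q\phi(x)-\phi(Qx)$. Then
$$\gamma\,G\,\Gamma(x)\le\ell\,G|Ax| .$$

*Proof.* Convexity and $\phi(0)=0$ give $\phi(\gamma Qx)\le\gamma\phi(Qx)$. Hence
$$\gamma\Gamma(x)\le\gamma Q\phi(x)-\phi(\gamma Qx)=-A\phi(x)+\big(\phi(x)-\phi(\gamma Qx)\big)\le-A\phi(x)+\ell|Ax| .$$
Multiply by $G$ and use $\phi\ge0$. ∎

**Lemma 3.** Let $J,m\ge1$ be integers. Suppose $\Delta\mathbf 1\ge x_0\ge x_1\ge\dots\ge x_J\ge0$, and put $d_j=x_{j-1}-x_j$. Then
$$\gamma\,G\sum_{j=1}^JF_\alpha(d_j)\;\le\;\frac{24\ln(1+J)}{m}\;G\sum_{j=0}^J|Ax_j|\;+\;9\alpha m^2H\Delta\,\mathbf 1 .$$

*Proof.* We may assume $\Delta>0$. Put $\theta=\Delta/J$ and
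$$\phi(z)=(z+\theta)\ln(1+z/\theta)-z .$$
Then $\phi(0)=0$, $\phi'(z)=\ln(1+z/\theta)$ and $\phi''(z)=1/(z+\theta)$. So Lemma 2 applies with $\ell=\ln(1+J)$. By Taylor's theorem, the Bregman divergence of $\phi$ satisfies
$$D(z,\mu):=\phi(z)-\phi(\mu)-\phi'(\mu)(z-\mu)\ \ge\ \frac{(z-\mu)^2}{2(\theta+\max\{z,\mu\})}. \tag{3}$$
Moreover, $\Gamma(x)(s)=\mathbb E\,D\big(x(s'),(Qx)(s)\big)$ for $s'\sim Q(s,\cdot)$.

*Step 1: windows.* For $0\le i\le J-m$, the $i$-th window is the index set $\{i+1,\dots,i+m\}$. Its total increment is
$$W_i=x_i-x_{i+m}=d_{i+1}+\dots+d_{i+m}.$$
Call $j$ *interior* if $m\le j\le J-m+1$. An interior index lies in exactly $m$ windows. At most $2m-2$ indices are not interior.

Put $U_j=x_{j-m}-x_{j+m-1}$ for interior $j$, and $U_j=\Delta\mathbf 1$ otherwise. Then $U_j\ge d_j$, and $U_j\ge W_i$ whenever window $i$ contains $j$. Each increment occurs in at most $2m-1$ of the interior $U_j$, so $\sum_jU_j\le4m\Delta\mathbf 1$.

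Fix a state $s$ and set
$$\mu_j=(Qd_j)(s),\qquad\nu_i=(QW_i)(s),\qquad c_j=\theta+2(QU_j)(s),\qquad\beta_j=mc_j .$$
Then $\beta_j\ge c_j\ge\max\{\mu_j,\theta\}$, and
$$\sum_j\beta_j\le m(\Delta+8m\Delta)\le9m^2\Delta. \tag{4}$$
Now fix a next state $s'$. Call $j$ *light* if $d_j(s')\le c_j$, and *heavy* otherwise.

*Step 2: light indices.* If $j$ is light, then $\theta+\max\{d_j(s'),\mu_j\}\le2c_j$. By (3),
$$\psi_{\beta_j}\big(d_j(s')-\mu_j\big)\le\frac{(d_j(s')-\mu_j)^2}{mc_j}\le\frac4m\,D\big(d_j(s'),\mu_j\big). \tag{5}$$

*Step 3: heavy indices.* A heavy index is interior, since otherwise $c_j>2\Delta$. It also has $d_j(s')>\mu_j\ge0$, so $\psi_{\beta_j}(d_j(s')-\mu_j)\le d_j(s')$.

Suppose window $i$ contains a heavy index $j$, and write $w=W_i(s')$. Then
$$w\ge d_j(s')>c_j\ge\theta+2\nu_i .$$
Thus $w-\nu_i\ge(w+\theta)/2$, and (3) gives $D(w,\nu_i)\ge w/8$. Every heavy index lies in $m$ such windows, so
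$$\sum_{j\text{ heavy}}d_j(s')\le\frac1m\sum_{\substack{i:\text{ window }i\text{ contains}\\ \text{a heavy index}}}W_i(s')\le\frac8m\sum_iD\big(W_i(s'),\nu_i\big). \tag{6}$$

*Step 4: summation.* Use $\beta_j$ in the definition of $F_\alpha(d_j)(s)$. Add (5) over the light indices to (6), average over $s'\sim Q(s,\cdot)$, and use (4). Since $s$ was arbitrary,
$$\sum_jF_\alpha(d_j)\le\frac4m\sum_j\Gamma(d_j)+\frac8m\sum_i\Gamma(W_i)+9\alpha m^2\Delta\mathbf 1 .$$
Multiply by $\gamma G$ and apply Lemma 2. Each of $\sum_j|Ad_j|$ and $\sum_i|AW_i|$ is at most $2\sum_{j=0}^J|Ax_j|$, which proves the lemma. ∎

## 4. Multilevel value iteration

Set
$$K=\lceil\log_2(32H)\rceil,\qquad T=2^K,\qquad m=480K^2,\qquad\alpha_k=\frac{2^{-k}}{9Km^2}\quad(0\le k<K).$$

### 4.1 A dyadic identity

Given vectors $v_0,v_1,\dots$, put $v_t=v_0$ for $t<0$. Define block averages and their increments by
$$b_{k,j}=2^{-k}\sum_{(j-1)2^k<t\le j2^k}v_t,\qquad d_{k,j}=b_{k,j}-b_{k,j-1}.$$
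Thus $b_{k,0}=v_0$ and $d_{k,0}=0$. If the $v_t$ are nondecreasing in $t$, every $d_{k,j}$ is nonnegative.

For $0\le k<K$, $1\le j\le J_k:=T/2^k-1$ and $0\le t<T$, let
$$\lambda_{k,j}(t)=\begin{cases}1&\text{if $j$ is odd and }\lfloor t/2^k\rfloor=j,\\ 1/2&\text{if $j$ is even and }\lfloor t/2^k\rfloor\in\{j,j+1\},\\ 0&\text{otherwise.}\end{cases}$$
Then
$$v_t=v_0+\sum_{k,j}\lambda_{k,j}(t)\,d_{k,j},\qquad\qquad\sum_{t=0}^{T-1}\lambda_{k,j}(t)=2^k. \tag{7}$$

The second identity is immediate, since $J_k$ is odd. For the first, note that $b_{k+1,i}=\frac12(b_{k,2i}+b_{k,2i-1})$. Therefore
$$b_{k,j}-b_{k+1,\lfloor j/2\rfloor}=\begin{cases}\frac12d_{k,j}&\text{if $j$ is even},\\ d_{k,j}+\frac12d_{k,j-1}&\text{if $j$ is odd}.\end{cases}$$
Take $j=\lfloor t/2^k\rfloor$ and sum over $k<K$. The left side telescopes to $b_{0,t}-b_{K,0}=v_t-v_0$.

### 4.2 One epoch

**Epoch$(v_0,y)$.** The input is a vector $v_0\in\mathbb R^n$ and an estimate $y\in\mathbb R^M$ of $Pv_0$. For $t=0,\dots,T-1$:

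1. For each $k<K$ such that $t=j2^k$ for an integer $j\ge1$, compute $d_{k,j}$ and $\hat d_{k,j}=\mathrm{Low}_{\alpha_k}(d_{k,j})$.
2. Set $z_t=y+\sum_{k,j}\lambda_{k,j}(t)\,\hat d_{k,j}$.
3. For each state $s$, set $v_{t+1}(s)=\max\big\{v_t(s),\ \max_a\,[r(s,a)+\gamma z_t(s,a)]\big\}$.

Return $\bar v=\frac1T\sum_{t=0}^{T-1}v_t$.

The iterates are nondecreasing, so every call to $\mathrm{Low}$ has a nonnegative argument. Step 2 uses only indices with $j2^k\le t$, and at most the two latest at each level.

**Cost.** Level $k$ makes fewer than $T/2^k$ calls, each of $O(2^kK^5L^2)$ rounds. An epoch therefore makes fewer than $2T$ calls and takes $O(HK^6L^2)$ sample rounds and $O(MHK^6L^2)$ time. Each level stores two estimates, one block average and one running sum, so the memory is $O(MK)$.

**Proposition 4.** Suppose that $v_0\le v^*$, that $y\le Pv_0$, and that all calls in the epoch succeed. Put $\xi=(Pv_0-y)_{\pi^*}$. Then $z_t\le Pv_t$ and $v_t\le v^*$ throughout the epoch, and
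$$\|v^*-\bar v\|_\star\le\tfrac14\|v^*-v_0\|_\star+3\gamma\|G\xi\|_\infty .$$

*Proof.* By (2) and (7), $z_t\le Pv_t$. Induction and the Bellman equation then give $v_t\le v^*$. Define
$$u_t=v^*-v_t\ge0,\qquad e_t=(Pv_t-z_t)_{\pi^*}\ge0,\qquad\bar e=\frac1T\sum_{t=0}^{T-1}e_t,$$
$$\Delta=\|u_0\|_\star,\qquad R=\Big\|\frac1T\sum_{t=0}^{T-1}G|Au_t|\Big\|_\infty .$$
We have $u_t\le u_0\le\Delta\mathbf 1$. By the triangle inequality, $\|v^*-\bar v\|_\star\le R$, so it suffices to bound $R$.

*Residuals are controlled by errors.* Step 3 gives $v_{t+1}\ge r_{\pi^*}+\gamma(Qv_t-e_t)$. Equivalently, $u_{t+1}\le\gamma Qu_t+\gamma e_t$, so
$$Au_t\le f_t:=(u_t-u_{t+1})+\gamma e_t .$$
Since $f_t\ge0$, it follows that $|Au_t|\le2f_t-Au_t$. Multiplying by $G$ gives
$$G|Au_t|\le2Gf_t-u_t\le2Gf_t .$$
Average over $t$. The differences $u_t-u_{t+1}$ sum to at most $\Delta\mathbf 1$, and $T\ge32H$, so
$$R\le\frac{\Delta}{16}+2\gamma\|G\bar e\|_\infty. \tag{8}$$

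*Errors are controlled by residuals.* By (2) and both identities in (7),
$$\bar e\le\xi+\sum_{k<K}\frac{2^k}{T}\sum_{j=1}^{J_k}F_{\alpha_k}(d_{k,j}).$$
Fix $k$ and put $x_j=v^*-b_{k,j}$ for $0\le j\le J_k$. This sequence satisfies the hypothesis of Lemma 3, with increments $d_{k,j}$.

We have $x_0=u_0$. The other $x_j$ are averages of $u_t$ over disjoint blocks of $2^k$ times in $\{1,\dots,T-1\}$. Hence
$$\frac{2^k}{T}\Big\|G\sum_{j=0}^{J_k}|Ax_j|\Big\|_\infty\le\Delta+R .$$
Also $\ln(1+J_k)\le K$. By Lemma 3, level $k$ contributes at most
$$\frac{24K}{m}(\Delta+R)+9\cdot2^k\alpha_km^2\,\frac HT\,\Delta\ \le\ \frac{\Delta+R}{20K}+\frac{\Delta}{32K}$$
to $\gamma\|G\bar e\|_\infty$. Summing over the $K$ levels,
$$\gamma\|G\bar e\|_\infty\le\gamma\|G\xi\|_\infty+\frac{\Delta+R}{20}+\frac\Delta{32}. \tag{9}$$

Substituting (9) into (8) gives $\frac9{10}R\le\frac9{40}\Delta+2\gamma\|G\xi\|_\infty$, which implies the claim. ∎

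### 4.3 The full algorithm

Run $E$ epochs. The first starts at $v_0=0$, and each later one starts at the output of the previous one. Section 5 specifies $E$ and the estimate $y$. Computing $y$ uses at most one further call to $\mathrm{Low}$ per epoch, and $y\le Pv_0$ whenever that call succeeds.

Every call uses fresh rounds, so Lemma 1 applies conditionally on the past. Choose $L=O(\log(2MHE/\delta))$ such that $28\,MTEL\,e^{-L}\le\delta$. By a union bound over calls and rows, all calls succeed with probability at least $1-\delta$. We work on this event.

To obtain a policy, keep a record $(\hat v,\pi)$ across all epochs. Initially $\hat v=0$ and $\pi$ is arbitrary. Whenever step 3 finds $\max_a[r(s,a)+\gamma z_t(s,a)]>\hat v(s)$, set $\hat v(s)$ to this maximum and $\pi(s)$ to a maximizing action. The final output is $(\hat v,\pi)$.

By induction, $\hat v$ dominates every iterate so far, and hence every epoch output. We also have the invariant
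$$\hat v\le r_\pi+\gamma P_\pi\hat v .$$
It holds initially because $r\ge0$. It holds at an updated state because $z_t\le Pv_t\le P\hat v$. It persists at the other states because $\hat v$ only increases.

Iterating the invariant gives $\hat v\le v^\pi$. So if the last epoch returns $\bar v$ with $\|v^*-\bar v\|_\star\le\varepsilon$, then $(\hat v,\pi)$ is an $\varepsilon$-solution.

## 5. Proofs of Theorems 1–3

### Proof of Theorem 1

In each epoch, compute $y=Pv_0$ with one batch query. Then $\xi=0$, and Proposition 4 contracts the residual norm of the error by a factor of $4$. That norm starts at $\|v^*\|_\star\le H$, so $E=\lceil\log_2(2H/\varepsilon)\rceil$ epochs suffice. The resource bounds follow from Section 4.2.

If $P$ is explicit, a batch query takes $O(\mathrm{nnz}(P))$ time. After computing prefix sums of the nonzero entries of each row, a sample takes $O(\log(2n))$ time by binary search. ∎

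### Proof of Theorem 2

Let $\sigma(x)=\sqrt{Q(x^2)-(Qx)^2}$ be the vector of one-step standard deviations under $\pi^*$. For $x\ge0$, Lemma 2 with $\phi(z)=z^2$ gives $\gamma G(\sigma(x)^2)\le2\|x\|_\infty G|Ax|$. The rows of $G$ sum to $H$, so by Cauchy–Schwarz,
$$\gamma\|G\sigma(x)\|_\infty\le\sqrt{2H\,\|x\|_\infty\|x\|_\star}. \tag{10}$$

Put $\Sigma=\gamma\|G\sigma(v^*)\|_\infty$. For $x=v^*-(\min v^*)\mathbf 1$, the entries of $Ax=r_{\pi^*}-(1-\gamma)(\min v^*)\mathbf 1$ lie in $[-1,1]$. Thus $\|x\|_\star\le H$, and (10) gives $\Sigma\le H\sqrt{2\,\mathrm{sp}(v^*)}$.

Let $\alpha=1/(2000N)$. In each epoch use
$$y=(\min v_0)\mathbf 1+\mathrm{Low}_\alpha\big(v_0-(\min v_0)\mathbf 1\big).$$
By (1) and (2), we have $y\le Pv_0$ and $\xi\le2\sqrt\alpha\,\sigma(v_0)+\alpha\,\mathrm{sp}(v_0)\mathbf 1$.

Write $u_0=v^*-v_0\ge0$ and $\Delta=\|u_0\|_\star$. Then $\sigma(v_0)\le\sigma(v^*)+\sigma(u_0)$ and $\mathrm{sp}(v_0)\le\mathrm{sp}(v^*)+\Delta$. Applying (10) to $u_0$,
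$$3\gamma\|G\xi\|_\infty\le6\sqrt\alpha\,\Sigma+3\alpha H\,\mathrm{sp}(v^*)+\big(6\sqrt{2\alpha H}+3\alpha H\big)\Delta .$$
Since $\alpha H\le1/2000$, the coefficient of $\Delta$ is less than $1/4$. Proposition 4 now gives
$$\|v^*-\bar v\|_\star\le\tfrac12\Delta+6\sqrt\alpha\,\Sigma+3\alpha H\,\mathrm{sp}(v^*).$$

After $E=\lceil\log_2(4N)\rceil$ epochs, the error is at most $H/(4N)+12\sqrt\alpha\,\Sigma+6\alpha H\,\mathrm{sp}(v^*)$. Therefore
$$\|v^*-\hat v\|_\infty\le\frac{\Sigma}{3\sqrt N}+\frac{H\,(1+\mathrm{sp}(v^*))}{4N}. \tag{11}$$

We have $1+\mathrm{sp}(v^*)\le2H\le2N$. Together with the bound on $\Sigma$, this shows that the right side of (11) is at most $(\sqrt2/3+\sqrt2/4)\,\varepsilon_N\le\varepsilon_N$.

Each epoch takes $O(L^2(N+HK^6))$ sample rounds, with $O(M)$ time per round on average. For the last claim of the theorem, take $N=2H^3/\varepsilon^2$, which is at least $H$. ∎

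### Proof of Theorem 3

We use the reduction to discounting [JS21, WWY22] and choose the horizon from the data, as in [ZC25].

In a weakly communicating MDP, the optimal gain is a constant $\rho^*$, attained by a deterministic stationary policy. An optimal bias $h^*$ satisfies $\rho^*+h^*(s)=\max_a[r+Ph^*](s,a)$ [P94, Chapters 8–9]. We need two standard facts, valid for every discount.

First, let $P_\pi^\infty$ be the Cesàro limit of the powers of $P_\pi$. The gain of $\pi$ is $\rho^\pi=P_\pi^\infty r_\pi=(1-\gamma)P_\pi^\infty v^\pi$. Hence, for every $\pi$ and $s$,
$$\rho^\pi(s)\ge\frac{\min v^\pi}{H},\qquad\rho^*\le\frac{\max v^*}{H}. \tag{12}$$

Second, the discounted Bellman operator does not increase the vector $h^*+(H\rho^*-\min h^*)\mathbf 1$, and does not decrease the vector $h^*+(H\rho^*-\max h^*)\mathbf 1$. Both statements follow by substitution. So $v^*$ lies between these two vectors, and
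$$\mathrm{sp}(v^*)\le2\,\mathrm{sp}(h^*). \tag{13}$$

*Algorithm.* For $\Lambda=1,2,4,\dots$, run Theorem 2 with
$$H=5\Lambda/\varepsilon,\qquad N=100\Lambda/\varepsilon^2\ge H,$$
and failure probability $\delta/(2\Lambda)$. Stop and return $\pi$ as soon as $\mathrm{sp}(\hat v)\le3\Lambda$.

With probability at least $1-\delta$, every run succeeds. In each run we then have $\hat v\le v^\pi\le v^*$, and $g=\|v^*-\hat v\|_\infty$ satisfies
$$g^2\le\tfrac14\Lambda\,(1+\mathrm{sp}(v^*)),\qquad|\mathrm{sp}(\hat v)-\mathrm{sp}(v^*)|\le g .$$

*Correctness.* When the algorithm stops, $g^2\le\Lambda(4\Lambda+g)/4$, so $g\le2\Lambda$. By (12),
$$\rho^*-\rho^\pi(s)\le\frac{\mathrm{sp}(\hat v)+g}{H}\le\frac{5\Lambda}{H}=\varepsilon .$$

*Termination.* If $\Lambda\ge\Lambda^*$, then (13) gives $g\le\Lambda$ and $\mathrm{sp}(\hat v)\le3\Lambda$. So the algorithm stops with $\Lambda<2\Lambda^*$. Summing the costs of the runs proves the theorem. ∎

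## 6. Proof of Theorem 4

### 6.1 The trade-off

We use the proximal reduction and the sample-reuse idea of [JKSW25], with Theorem 1 as the inner solver. To justify reuse, we round to a randomly shifted grid, as in [SZ99].

Put $H'=H/B$ and $\gamma'=1-1/H'$, so that $\gamma-\gamma'=(B-1)/H$. For $x\in[0,H]^n$, let $\Phi(x)$ be the optimal value of the MDP with transitions $P$, discount $\gamma'$, and rewards
$$r+(\gamma-\gamma')Px\in[0,B]^M .$$
Then $\Phi(x)\in[0,H]^n$, and the Bellman equation gives $\Phi(v^*)=v^*$. Changing each reward by at most $c$ changes the optimal value by at most $H'c$. Hence $\Phi$ is $(1-1/B)$-Lipschitz in the sup norm.

Set
$$\varepsilon'=\frac{\varepsilon}{4H},\qquad\eta=\frac{\varepsilon'}{2B},\qquad i_*=\Big\lceil B\ln\frac{2H}{\varepsilon'}\Big\rceil,\qquad\zeta=\frac{\delta\eta}{4n\,i_*}.$$
Draw independent uniform shifts $\omega_i\in[0,\eta)$. Let $\mathrm{rd}_i$ round each coordinate down to the grid $\omega_i+\eta\mathbb Z$ and then clip it to $[0,H]$.

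Define the *ideal sequence* by $x_0=0$ and $x_{i+1}=\mathrm{rd}_i(\Phi(x_i))$. It satisfies
$$\|x_{i+1}-v^*\|_\infty\le(1-1/B)\|x_i-v^*\|_\infty+\eta,$$
so $\|x_{i_*}-v^*\|_\infty\le He^{-i_*/B}+B\eta\le\varepsilon'$.

The algorithm follows the same recursion but evaluates $\Phi$ by Theorem 1, after dividing the rewards by $B$. It asks for error $\zeta$ in the original scale and failure probability $\delta/(2i_*)$. Each evaluation needs $\tilde O(1)$ batch queries and $\tilde O(H')$ sample rounds. These rounds are drawn once and reused in all evaluations.

The ideal sequence is independent of the samples. So, with probability at least $1-\delta/2$, the solver is $\zeta$-accurate on every ideal input $x_i$ with $i<i_*$.

Also, $\omega_i$ is independent of $\Phi(x_i)$. So, with probability at least $1-2n\,i_*\zeta/\eta=1-\delta/2$, no coordinate of any $\Phi(x_i)$ lies within $\zeta$ of the $i$-th grid.

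On both events, induction shows that the computed sequence equals the ideal one.

One more batch query gives a policy $\pi$ that is greedy for $x_{i_*}$. It satisfies $v^*-r_\pi-\gamma P_\pi v^*\le2\varepsilon'\mathbf 1$, and hence $v^\pi\ge v^*-2H\varepsilon'\mathbf 1$. Thus $(x_{i_*}-3H\varepsilon'\mathbf 1,\pi)$ is an $\varepsilon$-solution. The total cost is $\tilde O(B)$ batch queries and $\tilde O(H/B)$ sample rounds.

### 6.2 Simulating samples by batch queries

The next lemma is a form of $\ell_1$-sampling from linear sketches [AKO11, JW18]. We give a short proof for probability vectors.

**Lemma 5.** For $\delta'\in(0,1)$, one can simulate a sample round with $\mathrm{polylog}(2M/\delta')$ batch queries. Precisely, the output can be coupled to a true sample round so that the two agree with probability at least $1-\delta'$.

*Proof.* Let $L'$ be an integer, chosen below. One *trial* is as follows.

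For each state $j$, draw an independent Poisson process on $[1,\infty)$ with intensity $dx/x^2$. Give each of its points the label $j$ and $L'$ independent uniform signs. For a row $p$ of $P$, a point at $x$ with label $j$ has *weight* $p_jx$.

For all rows simultaneously, $1+L'+\lceil\log_2n\rceil$ batch queries compute:

- the total weight $Z$;
- the signed total weights $Z_1,\dots,Z_{L'}$;
- for each bit position, the total weight of the points whose label has a $1$ there.

A row *accepts* the trial if $Z\ge2$ and $|Z_l|\ge0.8Z$ for all $l$. It then outputs the label obtained by a weighted majority vote in each bit.

Fix a row $p$. If $p_j>0$, the weights with label $j$ form a Poisson process with intensity $p_j\,dw/w^2$ on $[p_j,\infty)$. Call a point *large* if its weight is at least $1$. The large weights form a Poisson process with intensity $dw/w^2$ on $[1,\infty)$. Their labels are independent draws from $p$, independent of the weights, the signs, and the other points. Acceptance does not depend on these labels.

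Call a trial *dominated* if some point has weight greater than $Z/2$. In an accepted and dominated trial, that point is large and the vote returns its label. Conditioned on all weights and signs, the output therefore has law exactly $p$.

If a trial is not dominated, the squared weights sum to at most $Z^2/2$. By Chebyshev's inequality, it is accepted with probability at most $(25/32)^{L'}$.

It remains to show that acceptance is likely enough. Put $\chi=1+\ln n$. The points that are not large have expected total weight $\sum_jp_j\ln(1/p_j)\le\chi$. So their total is at most $2\chi$ with probability at least $1/2$. Independently, with probability $1/(18e\chi)$, there is exactly one large point and its weight is at least $18\chi$. On both events this point carries at least $0.9Z$, and the trial is accepted. Hence acceptance has probability at least $1/(100\chi)$.

Run $\lceil100\chi L'\rceil$ trials, and let each row use its first accepted trial. A row *fails* if it accepts no trial or if its first accepted trial is not dominated. Some row fails with probability at most
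$$M\Big(e^{-L'}+\lceil100\chi L'\rceil\,(25/32)^{L'}\Big),$$
which is at most $\delta'$ for a suitable $L'=O(\log(2M/\delta'))$.

For the coupling, replace the output of each failed row by an independent draw from that row. The result has the correct marginal in every row, so it is a sample round. ∎

To finish the proof of Theorem 4, take $B=\sqrt H$ in Section 6.1, with failure probability $\delta/2$. Simulate its $\tilde O(\sqrt H)$ sample rounds independently by Lemma 5, with total failure probability $\delta/2$. The simulated rows are dependent within a round, which our definition of a sample round allows. The total is $\tilde O(\sqrt H)$ batch queries. ∎

## 7. What remains open

We do not prove lower bounds matching Theorem 1 or Theorem 4. Improving the exponent of $H$ in Theorem 1 would mean beating value iteration even when each row of $P$ has only a constant number of nonzero entries. Our analysis averages over time along one fixed optimal policy, so it does not cover two-player stochastic games. We have not optimized constants or logarithmic factors.
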